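\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsthm, hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{c_{\mathrm{EHZ}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[Gromov width of non-symmetric convex bodies]{Dimension-free bounds for the Gromov width of non-symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Gromov width of a convex body in $\R^{2n}$ is at least its Ekeland--Hofer--Zehnder capacity divided by $16(s+1)^2$, where $s$ is the asymmetry of its projection along any one Lagrangian subspace. It follows that the two capacities are equivalent, uniformly in the dimension, on all convex bodies whose circumradius is comparable to their volume radius.
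\end{abstract}

\maketitle

\section{Introduction}

Two basic symplectic invariants are attached to a convex body $K\subset\R^{2n}$. Its Gromov width $w_G(K)$ is the supremum of the numbers $\pi r^2$ such that the open ball of radius $r$ embeds symplectically into the interior of $K$ (\cite{Gro}). Its Ekeland--Hofer--Zehnder capacity $\cE(K)$ is the least action of a closed characteristic of $\partial K$ if this boundary is smooth, and is defined by continuity otherwise (see~\cite{HZ}). One always has $w_G(K)\leq\cE(K)$, and the inequality can be strict, as Haim-Kislev and Ostrover showed in~\cite{HKO}.

It is conjectured that all normalized symplectic capacities agree on convex bodies up to a factor which does not depend on the dimension (see~\cite{Ost,GO}). In particular, there should be a universal constant $C$ such that
\begin{equation}\label{eq:conj}
\cE(K)\leq C\, w_G(K).
\end{equation}
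John's theorem gives~\eqref{eq:conj} with $C=4n^2$ (see~\cite{Vit}). The volume bound that~\eqref{eq:conj} would imply was established by Artstein-Avidan, Milman and Ostrover in~\cite{AMO}. For centrally symmetric bodies, Gluskin and Ostrover proved in~\cite{GO} that $\cE$ is equivalent to the cylindrical capacity. The closest result to ours is the recent theorem of OpenAI (\cite{OAI}) that the product of a centrally symmetric body with its polar has Gromov width $4$. As a consequence, all normalized capacities coincide on Lagrangian products of two centrally symmetric bodies (see~\cite{SLP}).

In this paper, we prove~\eqref{eq:conj} for large classes of convex bodies which need be neither centrally symmetric nor products. Our only requirement is that one projection of $K$ along a Lagrangian subspace be not too far from symmetric. We do not settle~\eqref{eq:conj} for all convex bodies; see Remark~\ref{rem:limit}.

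The proof has two parts. We first convert the absence of short closed characteristics into a large Lagrangian graph inside $K$. This is done by minimizing a penalized action over paths, in the spirit of the construction of Lagrangian graphs from action potentials in~\cite{CIPP}; Clarke's dual action principle keeps the minimizing paths short. Sliding the graph along a section of $K$ yields a Lagrangian product, one factor of which may be very asymmetric. We then embed a ball into this product by the holomorphic method of~\cite{OAI}. The momenta produced in loc.\ cit.\ take both signs, which is why symmetry is needed there. We use a different planar function, for which they are all non-negative.

We need some notation to give precise statements. The space $\R^{2n}=\R^n_q\times\R^n_p$ carries the form $\omega_0=\sum_i dq_i\wedge dp_i$. A convex body is a compact convex set with non-empty interior. The \emph{Minkowski asymmetry} of a convex body $P$ is
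$$
s(P)=\min\{s\geq 1: -(P-x)\subset s(P-x)\mbox{ for some point $x$}\};
$$
it equals $1$ exactly when $P$ has a centre of symmetry. Given a Lagrangian subspace $L\subset\R^{2n}$, we write $\pi_L:\R^{2n}\to\R^{2n}/L$ for the quotient map.

Section~\ref{sec:prelim} collects the results we borrow, and the Lagrangian graph is constructed in Section~\ref{sec:graph}. In Section~\ref{sec:lower}, we prove our main theorem.

\begin{theorem}\label{thm:main}
Let $K\subset\R^{2n}$ be a convex body, $L$ be a Lagrangian subspace and $s=s(\pi_L(K))$. Then
$$
w_G(K)\leq \cE(K)\leq 16\,(s+1)^2\, w_G(K).
$$
\end{theorem}

Nothing is assumed about the sections of $K$ parallel to $L$, nor about the way they move above $\pi_L(K)$. For instance, \eqref{eq:conj} holds with $C=64$ for every convex body of phase space which lies over a centrally symmetric region of configuration space and projects onto it.

In Section~\ref{sec:appl}, we show that a suitable subspace $L$ exists under an assumption on the volume alone. Let $B$ be the Euclidean unit ball of $\R^{2n}$. The volume radius of $K$ is $(\vol K/\vol B)^{1/2n}$.

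\begin{theorem}\label{thm:volume}
Let $K\subset\R^{2n}$ be a convex body whose circumradius is at most $A$ times its volume radius. Then
$$
\cE(K)\leq (20A)^4\, w_G(K).
$$
The same inequality holds for $K+K'$, where $K'$ is any centrally symmetric compact convex set.
\end{theorem}

Theorem~\ref{thm:main} also applies to bodies with symmetries other than the central one. These need not preserve the symplectic form.

\begin{corollary}\label{cor:group}
Let $\Gamma$ be a finite group of affine transformations of $\R^{2n}$ whose common fixed points form an isotropic affine subspace. Then every $\Gamma$-invariant convex body $K$ satisfies
$$
\cE(K)\leq 16\,|\Gamma|^2\, w_G(K).
$$
\end{corollary}

We end with an example showing that these bounds cannot be obtained by inscribing a centrally symmetric body in $K$ (Example~\ref{ex:orthant}).

\section{Convex bodies and their capacities}\label{sec:prelim}

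We denote covectors on $\R^{2n}$ by $(\xi,\eta)\in\R^n\times\R^n$. Let $K$ be a convex body containing the origin in its interior. Its support function
$$
h(\xi,\eta)=\max\{\xi\cdot q+\eta\cdot p:(q,p)\in K\}
$$
is non-negative, positively homogeneous and subadditive. By a \emph{path} we mean a continuous piecewise linear map $\gamma=(\xi,\eta):[0,1]\to\R^n\times\R^n$. Its length and its action are
$$
\ell(\gamma)=\int_0^1 h(\dot\gamma)\,dt\quad\mbox{ and }\quad a(\gamma)=\int_0^1\eta\cdot\dot\xi\,dt.
$$
Both are additive under concatenation.

\begin{theorem}[{Clarke}]\label{thm:Clarke}
Every closed path $\gamma$ satisfies
$$
4\,\cE(K)\,|a(\gamma)|\leq\ell(\gamma)^2.
$$
\end{theorem}

Indeed, by the dual action principle (\cite{Cla}; see also~\cite[Section 2]{AO}), $4\cE(K)$ is the infimum of the squared lengths of loops of symplectic area $1$. The inequality passes from smooth to arbitrary convex bodies by approximation. Sign conventions play no role, because $t\mapsto-\gamma(1-t)$ has the same length as $\gamma$ and the opposite action.

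We next recall how balls arise from holomorphic maps. Write $z=y+ix$ for the points of $\C^n$, and normalize $dd^c$ so that $dd^c|z|^2=\sum_i dy_i\wedge dx_i$. The capacity of a ball of radius $r$ is $\pi r^2$.

\begin{theorem}[{\cite[Section 2]{OAI}}]\label{thm:ball}
Let $\Omega\subset\C^n$ be an open set containing $0$, let $k\geq1$ be an integer and let $F:\Omega\to\C^m$ be a holomorphic map such that
\begin{enumerate}
\item $F^{-1}(0)=\{0\}$ and $|F(z)|=O(|z|^k)$ as $z\to0$;
\item the set $\{z\in\Omega:|F(z)|^2\leq r\}$ is compact for every $0<r<1$.
\end{enumerate}
Then the set $\{z\in\Omega:|F(z)|<1\}$, with the form $dd^c(|z|^2+|F|^2)$, contains a symplectically embedded ball of every capacity smaller than $\pi k$.
\end{theorem}

Finally, let us put the data of Theorem~\ref{thm:main} in a normal form. Both capacities are invariant under translations and linear symplectic maps. We may thus assume that $L=\{q=0\}$, that $\pi_L(q,p)=q$, and that $P=\pi_L(K)$ satisfies $-P\subset sP$. This inclusion forces the origin to be an interior point of $P$. Since $\pi_L$ maps the interior of $K$ onto that of $P$, a further translation along $L$ puts the origin in the interior of $K$. The inclusion $-P\subset sP$ now reads
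\begin{equation}\label{eq:asym}
h(-\xi,0)\leq s\,h(\xi,0)\quad\mbox{ for all $\xi\in\R^n$}.
\end{equation}
We set
\begin{equation}\label{eq:TQ}
T=\{p:(0,p)\in K\},\qquad \|x\|=\max_{v\in T}|v\cdot x|,\qquad Q=\{x:\|x\|\leq1\}.
\end{equation}
The set $T$ is a convex body of $\R^n$ with the origin in its interior, so $\|\cdot\|$ is a norm.

\begin{lemma}\label{lem:HB}
For each $x\in\R^n$, there exists $\xi_x\in\R^n$ such that $h(\xi_x,x)\leq\|x\|$.
\end{lemma}

\begin{proof}
On $L$, the linear form $(0,p)\mapsto x\cdot p$ is bounded above by $\|x\|$ times the gauge of $K$. By the Hahn--Banach theorem, it extends to a linear form $(\xi_x,x)$ on $\R^{2n}$ with the same upper bound.
\end{proof}

\section{A Lagrangian graph}\label{sec:graph}

We keep the normal form of Section~\ref{sec:prelim}, fix vectors $\xi_x$ as in Lemma~\ref{lem:HB}, and put
$$
M=\frac{(s+1)^2}{4\,\cE(K)},\qquad \lambda=\frac{1}{32M}=\frac{\cE(K)}{8(s+1)^2}.
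$$
Our goal is to find a Lagrangian graph over $\lambda Q$ in $\frac12K$.

For $x\in\R^n$, let $\mathcal P_x$ be the set of paths $\gamma=(\xi,\eta)$ with $\gamma(0)=0$ and $\eta(1)=x$. The endpoint $\xi(1)$ is free. Let $\varphi(x)=\frac12\,x\cdot\xi_{-x}$. The following lemma is the only place where the asymmetry of $P$ intervenes.

\begin{lemma}\label{lem:closing}
For every $\gamma\in\mathcal P_x$, we have
$$
|a(\gamma)+\varphi(x)|\leq M\,(\ell(\gamma)+\|x\|)^2.
$$
\end{lemma}

\begin{proof}
Append to $\gamma$ the segment with displacement $(\xi_{-x},-x)$. This segment has length at most $\|x\|$ and action $\varphi(x)$. It ends at a point $(\xi',0)$, and $h(\xi',0)\leq\ell(\gamma)+\|x\|$ by subadditivity. The segment from $(\xi',0)$ to the origin has action zero, and its length is at most $s(\ell(\gamma)+\|x\|)$ by~\eqref{eq:asym}. We obtain a closed path of action $a(\gamma)+\varphi(x)$ and of length at most $(s+1)(\ell(\gamma)+\|x\|)$. It remains to apply Theorem~\ref{thm:Clarke}.
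\end{proof}

Define
$$
g(x)=\inf\{2M\ell(\gamma)^2-a(\gamma):\gamma\in\mathcal P_x\}.
$$

\begin{lemma}\label{lem:increment}
The function $g$ is finite, and for all $x,\xi,\eta\in\R^n$,
\begin{equation}\label{eq:increment}
g(x+\eta)-g(x)+x\cdot\xi+\tfrac12\,\eta\cdot\xi\leq 16M\|x\|\,h(\xi,\eta)+2M\,h(\xi,\eta)^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\|x\|$. By Lemma~\ref{lem:closing}, any $\gamma\in\mathcal P_x$ of length $\ell$ satisfies
$$
2M\ell^2-a(\gamma)\geq\varphi(x)+2M\ell^2-M(\ell+r)^2=\varphi(x)+M\big((\ell-r)^2-2r^2\big).
$$
Hence $g(x)$ is finite. The segment from the origin to $(\xi_x,x)$ has length at most $r$, so the same lemma gives $g(x)\leq\varphi(x)+6Mr^2$. Comparing the two bounds, we see that a minimizing sequence $(\gamma_j)$ for $g(x)$ satisfies
$$
\limsup_j\ell(\gamma_j)\leq(1+\sqrt8)\,r\leq4r.
$$

Append to $\gamma_j$ the segment with displacement $(\xi,\eta)$. The new path belongs to $\mathcal P_{x+\eta}$; its length is $\ell(\gamma_j)+h(\xi,\eta)$ and its action is $a(\gamma_j)+x\cdot\xi+\frac12\eta\cdot\xi$. Therefore
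\begin{align*}
g(x+\eta)+x\cdot\xi+\tfrac12\,\eta\cdot\xi\leq{}&2M\ell(\gamma_j)^2-a(\gamma_j)\\
&+4M\ell(\gamma_j)\,h(\xi,\eta)+2M\,h(\xi,\eta)^2,
\end{align*}
and \eqref{eq:increment} follows in the limit.
\end{proof}

\begin{proposition}\label{prop:graph}
For every $0<\lambda'<\lambda$, there is a smooth function $\tilde g$ on $\R^n$ such that $(x,\nabla\tilde g(x))\in\frac12K$ for all $x\in\lambda'Q$.
\end{proposition}

\begin{proof}
Inequality~\eqref{eq:increment} with $\xi=0$ shows that $g$ is locally Lipschitz, hence differentiable almost everywhere. Let $x\in\lambda Q$ be a point of differentiability. Replace $(\xi,\eta)$ by $t(\xi,\eta)$ in~\eqref{eq:increment}, divide by $t>0$ and let $t$ tend to $0$. This gives
$$
\xi\cdot x+\eta\cdot\nabla g(x)\leq16M\|x\|\,h(\xi,\eta)\leq\tfrac12\,h(\xi,\eta)\quad\mbox{ for all $(\xi,\eta)$},
$$
that is, $(x,\nabla g(x))\in\frac12K$.

Let $\tilde g$ be the convolution of $g$ with an even smooth probability density supported in $(\lambda-\lambda')Q$. For $x\in\lambda'Q$, the point $(x,\nabla\tilde g(x))$ is an average of points $(x',\nabla g(x'))$ with $x'\in\lambda Q$. We conclude by the convexity of $K$.
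\end{proof}

\begin{corollary}\label{cor:product}
We have $w_G(K)\geq\frac{\lambda}{2}\,w_G(Q\times T)$.
\end{corollary}

\begin{proof}
Let $\lambda'$ and $\tilde g$ be as in Proposition~\ref{prop:graph}. The diffeomorphism
$$
(q,p)\longmapsto\big(\lambda'q,\ \nabla\tilde g(\lambda'q)+\tfrac12p\big)
$$
pulls $\omega_0$ back to $\frac{\lambda'}{2}\omega_0$. It maps $Q\times T$ into $\frac12K+\frac12K=K$, since $\{0\}\times T\subset K$. Now let $\lambda'$ tend to $\lambda$.
\end{proof}

\section{Lower bound}\label{sec:lower}

In view of Corollary~\ref{cor:product}, we have to embed a ball of definite size into $Q\times T$. The origin may be very close to the boundary of $T$, so only non-negative combinations of elements of $T$ are available as momenta.

\subsection{}
We begin with the planar function that replaces the conformal map of Gross (\cite{Gross}) used in~\cite{OAI}. Our model is $e^\zeta-1$. Its unit sublevel set is bounded by Grim Reaper curves, as is the domain by which Boudabra and Markowsky embed the uniform distribution in~\cite{BM}. We add an exponential factor, which makes the error term of Proposition~\ref{prop:W} negligible along the end of this domain.

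Let $\delta=1/100$ and
$$
S=\{\zeta=\rho+i\theta:\ \rho<\log3,\ |\theta|<3\pi/4\},\qquad f(\zeta)=(e^\zeta-1)\exp(-\delta e^{2\zeta/3}).
$$
The only zero of $f$ in $S$ is $\zeta=0$. Throughout this subsection, we write
$$
t=e^\rho,\qquad b=\delta\,t^{2/3}\cos(2\theta/3),\qquad G=\log|f|=\log|e^\zeta-1|-b.
$$
On the closure of $S$, we have $t^{1/3}\leq3/2$ and $0\leq b\leq3\delta$. Moreover,
\begin{equation}\label{eq:fprime}
|f'|\leq t+\tfrac83\,\delta\,t^{2/3}\leq2\,t^{2/3}.
\end{equation}

\begin{lemma}\label{lem:proper}
For every $r<1$, the set $\{\zeta\in S:|f(\zeta)|\leq r\}$ is compact.
\end{lemma}

\begin{proof}
If $\theta=\pm3\pi/4$, then $b=0$ and $|e^\zeta-1|>1$. If $t=3$, then $G\geq\log2-3\delta$. Thus $|f|>1$ on the boundary of $S$. Besides, $|f|$ tends to $1$ as $\rho\to-\infty$, uniformly in $\theta$.
\end{proof}

\begin{lemma}\label{lem:planar}
Let $\zeta\in S$.
\begin{enumerate}
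\item If $G\leq0$ at $\zeta$, then $b\geq\delta t/9$.
\item If $-b/12\leq G\leq0$ at $\zeta$, then $\partial_\rho G>0$ and $|f'/f|^2\leq\frac83\,\partial_\rho G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $|\theta|\leq2\pi/3$, then $\cos(2\theta/3)\geq\sin(\pi/18)>1/6$, and so $b\geq\delta t^{2/3}/6\geq\delta t/9$. Otherwise $|e^\zeta-1|^2\geq1+t$, and the assumption $G\leq0$ gives $b\geq\frac12\log(1+t)\geq t/8$.

(2) We have $f'/f=\alpha-\beta$ with
$$
\alpha=1+\frac{1}{e^\zeta-1}\quad\mbox{ and }\quad\beta=\tfrac23\,\delta\,e^{2\zeta/3}.
$$
Put $u=\log|e^\zeta-1|=G+b$. By assumption, $\frac{11}{12}b\leq u\leq3\delta$. Expanding $|\alpha|^2$ gives the identity $2\re\alpha=|\alpha|^2+1-e^{-2u}$, while $\re\beta=\frac23b$. Since $\partial_\rho G=\re(f'/f)$ and $1-e^{-2u}\geq2u(1-u)$, we get
$$
2\,\partial_\rho G\geq|\alpha|^2+\Big(\frac{11}{6}(1-3\delta)-\frac43\Big)b\geq|\alpha|^2+\frac b4>0.
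$$
On the other hand, $|\beta|^2=\frac49\delta^2t^{4/3}\leq\frac23\delta^2t\leq6\delta b$ by (1). Hence
$$
|f'/f|^2\leq\tfrac43|\alpha|^2+4|\beta|^2\leq\tfrac43|\alpha|^2+24\,\delta b\leq\tfrac43\big(|\alpha|^2+\tfrac b4\big).
$$
The two displayed inequalities prove (2).
\end{proof}

For an integer $k\geq2$ and $\rho+i\theta\in S$, define
$$
W_k(\rho+i\theta)=\int_{-\infty}^{\rho}\big|(f^k)'(\sigma+i\theta)\big|^2\,d\sigma.
$$
The integrand and each of its derivatives are $O(e^{4\sigma/3})$ as $\sigma\to-\infty$, uniformly in $\theta$. So $W_k$ is a smooth non-negative function on $S$, and
\begin{equation}\label{eq:dW}
\partial_\rho W_k=|(f^k)'|^2\geq0.
\end{equation}

\begin{proposition}\label{prop:W}
There is an absolute constant $C_0$ such that
$$
0\leq W_k(\zeta)\leq\tfrac43\,k\,|f(\zeta)|^{2k}+C_0\,k^{2/3}
$$
for all $k\geq2$ and all $\zeta\in S$ with $|f(\zeta)|<1$.
\end{proposition}

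\begin{proof}
Write $\zeta=\rho+i\theta$, and regard $G$ and $b$ as functions of $\sigma\in(-\infty,\rho]$ along the half-line $\sigma+i\theta$. We claim that $G<0$ on this half-line. Otherwise, $G$ would have a largest zero $\sigma_1<\rho$ and would be negative on $(\sigma_1,\rho]$. This contradicts Lemma~\ref{lem:planar}(2), by which $G'(\sigma_1)>0$.

Let $I$ be the set of those $\sigma\leq\rho$ at which $G+b/12\geq0$. The function $b$ is increasing in $\sigma$, so Lemma~\ref{lem:planar}(2) shows that $G+b/12$ has positive derivative at each point of $I$. It follows that $I$ is either empty or an interval with right endpoint $\rho$. By the same lemma,
$$
\int_I|(f^k)'|^2\,d\sigma=k^2\int_Ie^{2kG}\,|f'/f|^2\,d\sigma\leq\tfrac43\,k\int_I(e^{2kG})'\,d\sigma\leq\tfrac43\,k\,|f(\zeta)|^{2k}.
$$
Outside $I$, we have $G<-b/12\leq-\delta e^\sigma/108$ by Lemma~\ref{lem:planar}(1). Using~\eqref{eq:fprime} and substituting $t=e^\sigma$, we bound the rest of the integral by
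$$
4k^2\int_0^\infty t^{1/3}\,e^{-(k-1)\delta t/54}\,dt.
$$
This is an absolute constant times $k^2(k-1)^{-4/3}$, whence the result.
\end{proof}

\subsection{}
We now pass to higher dimensions. The map $\Phi$ below is built from the functions $W_k$ in the same way as the realization map of~\cite[Section 4]{OAI}.

\begin{proposition}\label{prop:onesided}
Let $T\subset\R^n$ be a convex body containing the origin in its interior, and let $Q$ be associated to $T$ as in~\eqref{eq:TQ}. Then $w_G(Q\times T)\geq1$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and choose $v_1,\ldots,v_m\in T$ whose convex hull contains $(1+\varepsilon)^{-1}T$. Extending the scalar product bilinearly, set
$$
\Omega=\{z=y+ix\in\C^n:\ v_j\cdot z\in S\mbox{ for }1\leq j\leq m\}.
$$
For $z\in\Omega$, we have
\begin{equation}\label{eq:position}
\|x\|\leq\kappa:=\tfrac{3\pi}{4}(1+\varepsilon).
\end{equation}
Furthermore, the inequalities $v_j\cdot y<\log3$ confine $y$ to a bounded set. There is thus a constant $C_1$ such that $y\in C_1T$ for all $z\in\Omega$.

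Given $k\geq2$, let $F:\Omega\to\C^m$ have components $F_j(z)=f(v_j\cdot z)^k$. The vectors $v_j$ span $\R^n$. Consequently, $F$ satisfies condition (1) of Theorem~\ref{thm:ball} and, thanks to Lemma~\ref{lem:proper}, condition (2) as well. So the open set $V=\{z\in\Omega:|F(z)|<1\}$ contains balls of all capacities below $\pi k$ for the symplectic form
$$
\omega=dd^c(|z|^2+|F|^2)=\sum_idy_i\wedge dx_i+\sum_j\big|(f^k)'(v_j\cdot z)\big|^2\,d(v_j\cdot y)\wedge d(v_j\cdot x).
$$

Consider the map
$$
\Phi:V\longrightarrow\R^{2n},\quad z\longmapsto(-x,p(z)),\qquad\mbox{where }\ p(z)=y+\sum_jW_k(v_j\cdot z)\,v_j.
$$
By~\eqref{eq:dW}, we have $\Phi^*\omega_0=\sum_idp_i\wedge dx_i=\omega$; in particular, $\Phi$ is a local diffeomorphism. If $z=y+ix$ and $z'=y'+ix$ belong to $V$, the monotonicity of $W_k$ in $\rho$ yields
$$
(p(z)-p(z'))\cdot(y-y')\geq|y-y'|^2.
$$
Therefore $\Phi$ is injective, and it is a symplectic embedding.

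It remains to locate its image. Let $z\in V$, so that $\sum_j|f(v_j\cdot z)|^{2k}<1$. By Proposition~\ref{prop:W}, the numbers $W_k(v_j\cdot z)$ are non-negative and their sum is at most $\frac43k+mC_0k^{2/3}$. As $T$ is convex and contains the origin, we get
$$
p(z)\in R_kT\quad\mbox{ with }\quad R_k=\tfrac43\,k+mC_0\,k^{2/3}+C_1.
$$
Together with~\eqref{eq:position}, this shows that the open set $\Phi(V)$ lies in $\kappa Q\times R_kT$. Rescaling the two factors, we obtain
$$
w_G(Q\times T)\geq\frac{\pi k}{\kappa R_k}.
$$
The numbers $m$ and $C_1$ do not depend on $k$, so the right hand side tends to $(1+\varepsilon)^{-1}$ as $k\to\infty$. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inequality holds because $\cE$ is a normalized symplectic capacity (\cite{HZ}). For the second one, put $K$ in the normal form of Section~\ref{sec:prelim}. Corollary~\ref{cor:product} and Proposition~\ref{prop:onesided} then give
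\[
w_G(K)\geq\frac\lambda2=\frac{\cE(K)}{16(s+1)^2}.\qedhere
\]
\end{proof}

\section{Convex bodies with a nearly symmetric Lagrangian projection}\label{sec:appl}

In this section, we exhibit the Lagrangian subspaces needed for Theorem~\ref{thm:volume} and Corollary~\ref{cor:group}, and we discuss the scope of the method.

\subsection{}
The next statement rests on the volume ratio argument of Szarek and Tomczak-Jaegermann (\cite{ST}). We give the details, since the subspace has to be Lagrangian.

\begin{proposition}\label{prop:volume}
Let $K\subset\R^{2n}$ be a convex body whose circumradius is at most $A$ times its volume radius. Then $s(\pi_L(K))\leq96A^2$ for some Lagrangian subspace $L$.
\end{proposition}

\begin{proof}
After rescaling, $K$ has circumradius $1$ and $\vol K\geq A^{-2n}\vol B$. We use Stein's identity (\cite{Ste})
$$
\int_{2K}\vol\big(K\cap(w-K)\big)\,dw=(\vol K)^2.
$$
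It allows us to choose the origin in $K$ so that $K_0=K\cap(-K)$ has volume at least $2^{-2n}\vol K$. As $K$ has diameter at most $2$, we have $K_0\subset B$ and $K\subset2B$.

Let $h_0$ be the support function of $K_0$; it is $1$-Lipschitz. Denote by $\sigma_H$ the uniform probability measure on the unit sphere of a subspace $H$. Integration in polar coordinates and the Blaschke--Santal\'o inequality give
$$
\int h_0^{-2n}\,d\sigma_{\R^{2n}}=\frac{\vol K_0^\circ}{\vol B}\leq\frac{\vol B}{\vol K_0}\leq(2A)^{2n}.
$$
The unitary group acts transitively on the unit sphere and preserves the set of Lagrangian subspaces. So $\sigma_{\R^{2n}}$ is an average of measures $\sigma_H$ with $H$ Lagrangian, and one of these satisfies
$$
\int h_0^{-2n}\,d\sigma_H\leq(2A)^{2n}.
$$

Let $r\in(0,1]$ be the minimum of $h_0$ on the unit sphere of $H$. This sphere is covered by at most $(3/r)^n$ closed balls of radius $r$ centred on it. Each such ball thus has $\sigma_H$-measure at least $(r/3)^n$. On the one centred at a minimum point, we have $h_0\leq2r$. Therefore
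$$
(r/3)^n(2r)^{-2n}\leq(2A)^{2n},\quad\mbox{ that is, }\quad r\geq\frac{1}{48A^2}.
$$
The subspace $L=H^\perp$ is Lagrangian, and $\pi_L$ identifies with the orthogonal projection onto $H$. We have shown that
$$
r(B\cap H)\subset\pi_L(K_0)\subset\pi_L(K)\subset2(B\cap H),
$$
whence $s(\pi_L(K))\leq2/r\leq96A^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Take $L$ as in Proposition~\ref{prop:volume}. Adding a centrally symmetric convex set does not increase the Minkowski asymmetry, so $s(\pi_L(K+K'))\leq96A^2$ as well. Since $A\geq1$, we have $16(96A^2+1)^2\leq(20A)^4$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:group}]
The centroid of $K$ is fixed by $\Gamma$; take it as the origin. Then $\Gamma$ acts linearly, and its fixed subspace lies in some Lagrangian subspace $L$. In particular, $|\Gamma|\geq2$. For $w\in K$, the vector $\sum_{\tau\in\Gamma}\tau w$ is fixed by $\Gamma$, so
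$$
-\pi_L(w)=\sum_{\tau\neq1}\pi_L(\tau w)\in(|\Gamma|-1)\,\pi_L(K).
$$
Hence $s(\pi_L(K))\leq|\Gamma|-1$, and we conclude by Theorem~\ref{thm:main}.
\end{proof}

\subsection{}
The bodies covered by our results may contain no centrally symmetric convex body of comparable capacity.

\begin{example}\label{ex:orthant}
Let $K=B\cap\R_{\geq0}^{2n}$. Its volume radius is $1/2$. By Theorem~\ref{thm:volume}, every image of $K$ under an orthogonal transformation satisfies~\eqref{eq:conj} with $C=40^4$.

In symplectic polar coordinates, the interior of $K$ becomes the product of the cube $(0,\pi/2)^n$ with the simplex $\{\mu\in\R_{>0}^n:\mu_1+\cdots+\mu_n<1/2\}$. Thus $w_G(K)\geq\pi/4$ by Traynor's construction (\cite{Tra}). Now let $K'\subset K$ be a centrally symmetric convex body. One of the coordinates of its centre is at most $1/\sqrt{2n}$. On $K'$, this coordinate takes its values in $[0,2/\sqrt{2n}]$, and the conjugate coordinate takes its values in $[0,1]$. Every normalized capacity of $K'$ is therefore at most $\sqrt{2/n}$.
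\end{example}

\begin{remark}\label{rem:limit}
Gluskin, Litvak and Tomczak-Jaegermann constructed in~\cite{GLT} convex bodies all of whose projections of proportional dimension have asymmetry tending to infinity with the dimension. For such bodies, the constant of Theorem~\ref{thm:main} is unbounded whatever the choice of $L$. Inequality~\eqref{eq:conj} for arbitrary convex bodies is thus not a consequence of Theorem~\ref{thm:main} applied to the body itself, and we leave it open.
\end{remark}

\end{document}
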